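\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\sloppy
\title{Fractal singular sets for Cosserat-type,\\ convex and polyconvex energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{125mm}
{\small\noindent{\bf Abstract.} We show that the classical dimension bounds for singular sets of minimizers cannot be improved in the absence of a monotonicity formula. On an $n$-dimensional cube, every $s\in(0,n-2)$ is the Hausdorff dimension of the singular set of a Lipschitz minimizer of a smooth uniformly convex integral $\int F(Du)\,dx$. The same dimensions occur for quadratic energies of maps into any manifold of dimension at least $n+3$, such as the Cosserat manifold $\R^3\times SO(3)$ for $n=3$. For smooth uniformly polyconvex integrands, every $s\in(0,n)$ occurs. In particular, their absolute minimizers can be singular in the plane.\\[2mm]
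{\bf MSC 2020.} 49N60; 35J47; 74G40; 58E20.}
\end{minipage}
\end{center}

\section{Introduction and statement of results}

Partial regularity is usually proved in two steps. First, an $\eps$-regularity theorem shows that the singular set is a null set for some Hausdorff measure. Then a monotonicity formula, if there is one, lowers the dimension further. For minimizing harmonic maps on an $n$-dimensional domain, the first step gives $\HH^{n-2}$-measure zero. The second gives dimension at most $n-3$, and isolated points if $n=3$ \cite{SU}. This paper asks whether the conclusion of the second step survives without its hypothesis.

The question comes up in Cosserat elasticity. There a deformation $\varphi:\Omega\to\R^3$ and a microrotation $R:\Omega\to SO(3)$ minimize an energy like
\[
\int_\Omega\Big(|P(R^tD\varphi-I)|^2+|DR|^p\Big)\,dx,
\]
where the linear map $P$ weights the deviatoric symmetric, skew and trace parts of a matrix by moduli $\mu_1,\mu_c,\mu_2$. Gastel \cite{Ga} observed that for $p=2$ this belongs to a class of energies studied by Luckhaus \cite{Lu}, so that the singular set is $\HH^1$-null. He then used a monotonicity formula to pass to isolated points and to $p$-harmonic tangent maps into $S^3$, which have since been excluded \cite{MMT}.

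That formula is sensitive to the form of the energy. Its proof uses $|P(A-A\nu\otimes\nu)|\le|PA|$ for unit vectors $\nu$. This holds if $P$ is a multiple of the identity, but it fails for $A=e_1\otimes e_2-e_2\otimes e_1$ and $\nu=e_2$ once $\mu_1>3\mu_c$. The same difficulty arises for the general isotropic curvature energy of Cosserat theory (see \cite{GN}) and for the Oseen--Frank energy of liquid crystals \cite{HKL}. One would therefore like an argument for isolated singularities that uses ellipticity alone. We shall see that there is none.

The gap between the two steps is present in each of the three standard classes of vectorial variational problems.

The first class consists of integrals $\int W(u,Du)\,dx$ with $W(y,\cdot)$ a positive definite quadratic form. The singular set of a minimizer is $\HH^{n-2}$-null, with or without a manifold constraint \cite{GG1,Lu}. The bound $n-3$ is known for coefficients of product form \cite{GG2,SU}. Point singularities were found by Giusti and Miranda \cite{GM}.

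The second class consists of integrals $\int F(Du)\,dx$ with $F$ smooth and uniformly convex and $D^2F$ bounded. This is the vectorial form of Hilbert's nineteenth problem. Minimizers are smooth if $n=2$, and for $n\ge3$ their singular sets have dimension less than $n-2$; see \cite{Gi,Mi}. Singular minimizers were constructed by Ne\v cas \cite{Ne} in high dimensions, and by \v Sver\'ak and Yan \cite{SY} and Mooney and Savin \cite{MS} for $n=3$. They are homogeneous maps with one singular point, and adding variables gives singular sets of dimension $n-3$.

In the third class, convexity is weakened to uniform quasiconvexity, for example to uniform polyconvexity as in nonlinear elasticity \cite{Ba}. Here the singular set is Lebesgue null \cite{Ev}, and for Lipschitz minimizers it has dimension less than $n$ \cite{KM}. Critical points and strong local minimizers can be nowhere $C^1$ \cite{MuS,Sz,KT}, but these examples are not absolute minimizers. In the plane, not even a one-homogeneous singular solution exists \cite{Ph}.

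To our knowledge, no absolute minimizer in these classes was known to have a singular set of dimension greater than $n-3$, and none was known to be singular for $n=2$. Our result is that all the upper bounds just quoted are optimal. By a minimizer we always mean an absolute minimizer among the $W^{1,2}$-maps with the same boundary values. The theorem collects Propositions \ref{quad}, \ref{poly} and \ref{conv}.

\begin{theorem}[singular sets of prescribed dimension]\label{main}
Let $n\ge2$ and $0<s<n$. There is a self-similar Cantor set $K$ in an open cube $Q\subset\R^n$, with $0<\HH^s(K)<\infty$, for which the following hold.

(i) Let $s<n-2$, and let $\NN\subset\R^k$ be a smooth submanifold of dimension at least $n+3$. There is a smooth $W:\R^k\times\R^{k\times n}\to\R$ such that $W(y,\cdot)$ is a positive definite quadratic form, independent of $y$ outside a compact set, and such that $\int_QW(u,Du)\,dx$ has a bounded minimizer $u:Q\to\NN$ which is smooth on $Q\setminus K$ and discontinuous at every point of $K$.

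(ii) Let $s<n-2$. For some $m$ there is a uniformly convex $F\in C^\infty(\R^{m\times n})$ with $D^2F$ bounded such that $\int_QF(Du)\,dx$ has a Lipschitz minimizer $u:Q\to\R^m$ which is smooth on $Q\setminus K$, while $Du$ is discontinuous at every point of $K$.

(iii) For every $s<n$, statement (ii) holds with uniform convexity replaced by the condition that $F(X)-c|X|^2$ is polyconvex for some $c>0$.
\end{theorem}

Discontinuity is meant in the essential sense. Part (i) applies to $n=3$ and $\NN=\R^3\times SO(3)$, and its integrands satisfy the conditions (A1) and (A2) of \cite{Lu} that are checked for the Cosserat energy in \cite[Section 3]{Ga}. Under those conditions, the singular set can therefore have any dimension in $(0,1)$.

The theorem has limitations. Our $W$ is not frame indifferent, so we do not decide whether singularities are isolated for the isotropic Cosserat or Oseen--Frank energies. In (ii) and (iii) the number $m$ depends on $n$ and $s$ and is not estimated, and we do not obtain analytic integrands.

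As in the examples above, we construct the map first and the integrand afterwards. The link between them is a quadratic null Lagrangian. This idea is due to Lin \cite{Li} for $x/|x|$, and to \v Sver\'ak and Yan \cite{SY} for convex integrands. The new ingredients are a compact space, modelled on Smale's solenoid \cite{Sm}, which replaces the sphere of the homogeneous examples, and two ways of producing positive null Lagrangians on it. Non-isolated singular points have been constructed in other settings, for instance for weak solutions of quasilinear systems \cite{Ma}, area-minimizing submanifolds \cite{Liu} and stationary harmonic maps \cite{JLY}. We do not use those constructions.

Section \ref{sect:cantor} introduces the Cantor set and the compact space, and Section \ref{sect:quad} proves (i). Section \ref{sect:int} reduces (ii) and (iii) to positivity properties of null Lagrangians. These are established in Section \ref{sect:poly} for the polyconvex case and in Section \ref{sect:conv} for the convex case.

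\section{A Cantor set with memory}\label{sect:cantor}

Fix $n\ge2$ and $s\in(0,n)$. Let $d$ be the smallest integer greater than $s$, and put $\rho:=2^{-d/s}<\frac12$ and $N:=2^d=\rho^{-s}$. Let $b_1,\dots,b_N$ be the points of $\{-1,1\}^d\times\{0\}\subset\R^n$, let
\[
S_i(x):=\rho x+(1-\rho)b_i,
\]
and let $K$ be the nonempty compact set with $K=\bigcup_iS_i(K)$. We fix $\sigma\in(1,\frac{1-\rho}\rho)$ and put $Q:=(-\sigma,\sigma)^n$. The cubes $S_i(\overline Q)$ are pairwise disjoint subsets of $Q$, hence $0<\HH^s(K)<\infty$. The set $Q\setminus K$ is connected, since each of its points lies on a hyperplane $\{x_j=\mbox{const}\}$ that misses $K$.

We also fix a closed cube $Q_0\subset Q$ containing all $S_i(\overline Q)$ in its interior, and put
\[
D:=Q_0\setminus\bigcup_iS_i(Q_0).
\]
Then $\overline D$ is a compact subset of $Q\setminus K$.

A map invariant under all the $S_i$ would have a branched image, which obstructs the construction of a smooth integrand. We separate the branches by a variable $t\in I:=(0,1)$ that records which $S_i$ have been used. Let
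\[
T_i(t):=\frac{t+2i-1}{2N+1}.
\]
The intervals $T_i(\overline I)$ are pairwise disjoint subsets of $I$. Let $\Theta\subset I$ be the Cantor set with $\Theta=\bigcup_iT_i(\Theta)$. For a word $w=i_1\dots i_k$ of length $|w|=k\ge0$, we write
\[
S_w:=S_{i_1}\circ\dots\circ S_{i_k},\qquad T_w:=T_{i_k}\circ\dots\circ T_{i_1}.
\]
On $(Q\setminus K)\times I$ we identify
\begin{equation}\label{rel}
(S_wx,t)\sim(x,T_wt).
\end{equation}
This defines an equivalence relation, because the partial map $(S_ix,t)\mapsto(x,T_it)$ is well defined and injective. Let $M$ be the quotient, $\pi$ the projection, and
\[
\Lambda:=\pi((Q\setminus K)\times\Theta).
\]

\begin{lemma}[the quotient]\label{quot}
$M$ is a smooth $(n+1)$-manifold, and every point of $Q\setminus K$ is the centre of a ball $B$ such that $\pi$ maps $B\times I$ diffeomorphically onto its image. We have $\pi^{-1}(\Lambda)=(Q\setminus K)\times\Theta$. Every point of $\Lambda$ has exactly one representative in $D\times\Theta$, and $\Lambda$ is compact.
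\end{lemma}

{\bf Proof.} For long words, $S_w(Q)$ is close to $K$. For every nonempty word, the fixed point of $S_w$ lies in $K$. Hence a small ball $B$ is disjoint from all $S_w(B)$ with $|w|\ge1$, and $\pi$ is injective on $B\times I$. The changes of coordinates are the affine maps in \eqref{rel}. The projection is open. The relation is closed, since the words stay bounded in length along a sequence of equivalent pairs converging in $(Q\setminus K)\times I$. Thus $M$ is Hausdorff.

The formula for $\pi^{-1}(\Lambda)$ holds because $T_it\in\Theta$ if and only if $t\in\Theta$. Given a point $(x,t)$ with $t=T_it'\in\Theta$, pass to $(S_ix,t')\in Q_0\times\Theta$. Then apply the partial map as long as the first coordinate lies in some $S_j(Q_0)$. This stops, since $x\notin K$, and it stops in $D\times\Theta$. The representative is unique, since $S_w(D)\cap D=\emptyset$ for $|w|\ge1$. Finally, $\Lambda=\pi(\overline D\times\Theta)$.\qed

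An open set on which $\pi$ is injective will be called a {\em chart}, and will be identified with its image. A {\em function of degree $\kappa$} is a smooth function $f$ on $\pi^{-1}(O)$, for some open neighbourhood $O$ of $\Lambda$, such that
\begin{equation}\label{deg}
f(S_ix,t)=\rho^\kappa f(x,T_it).
\end{equation}
We shrink $O$ whenever convenient. Functions of degree $0$ are simply functions on $O$. In any degree, the sign and the support of $f$ are well defined in $O$. The operators $\partial_j$, $D_x$ and $\Div$ act on $x$ only, and lower the degree by one.

To produce such functions, let $K^*:=\bigcup_wS_w^{-1}(K)$, so that $K^*\cap Q=K$. We call $A\subset\R^n$ {\em $c_0$-admissible} if
\[
\dist(y,K^*)\ge c_0(1+|y|)\qquad\mbox{for all }y\in A.
\]
Every compact subset of $Q\setminus K$ is admissible for some $c_0>0$.

\begin{lemma}[periodization]\label{per}
Let $h\in C^\infty(\R^n\times\overline I)$ vanish for $x$ outside a compact $c_0$-admissible set $A$. There is $J$, depending only on $c_0$, such that the sum over all words
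\[
h^\sharp(x,t):=\sum_v\rho^{\kappa|v|}h(S_v^{-1}x,T_vt),\qquad x\in Q_J\setminus K,\quad Q_J:=\bigcup_{|w|=J}S_w(Q),
\]
determines a function of degree $\kappa$. It satisfies $\partial_j(h^\sharp)=(\partial_jh)^\sharp$, the latter taken in degree $\kappa-1$.

If $A\subset Q\setminus K$, then $h^\sharp$ is the sum of $h$ over all representatives of a point, weighted according to \eqref{deg}. In particular, if $h$ has compact support in a chart, then $h^\sharp=h$ in that chart and $h^\sharp=0$ off it.
\end{lemma}

{\bf Proof.} Suppose $S_v^{-1}x\in A$. From $S_v(K)\subset K\subset S_v(K^*)$ we get
\begin{equation}\label{dist}
c_0\le\frac{\dist(x,K)}{\rho^{|v|}(1+|S_v^{-1}x|)}\le C.
\end{equation}
The upper bound shows that the sum is locally finite. The denominator equals $\rho^{|v|}+|x-S_v(0)|$. So the lower bound shows that, for $x\in S_i(Q)$ close enough to $K$ in terms of $c_0$, only words beginning with $i$ contribute. This gives \eqref{deg} for $x\in Q_J\setminus K$ if $J$ is large. Every point of $\Lambda$ has a representative with $x\in Q_J$, and we extend $h^\sharp$ to the other representatives by \eqref{deg}. The formula for the derivative is the chain rule.

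If $A\subset Q\setminus K$, each contributing pair $(S_v^{-1}x,T_vt)$ is equivalent to $(x,t)$. The remaining representatives have their first coordinate in $Q_J$, which misses $A$.\qed

The dimension $s$ enters Theorem \ref{main} (i) and (iii) through the next lemma.

\begin{lemma}[fields of positive divergence]\label{div}
If $s<n-\kappa$, there is a vector field $Z$ of degree $1-\kappa$, with values in $\R^n$, such that $\Div Z>0$ on $\Lambda$.
\end{lemma}

{\bf Proof.} Choose $0\le\psi\in C_c^\infty(Q\setminus K)$ with $\psi>0$ on $\overline D$, and let $\psi_1:=\rho^{-\kappa}\sum_i\psi\circ S_i^{-1}$. In degree $-\kappa$ we have $\psi_1^\sharp=\psi^\sharp$, and this function is positive on $\Lambda$. Moreover $\int\psi_1=\theta\int\psi$ with $\theta:=\rho^{n-\kappa-s}<1$. Since $Q\setminus K$ is connected, $\psi_1-\theta\psi=\Div h$ for some $h\in C_c^\infty(Q\setminus K,\R^n)$. Then $Z:=h^\sharp$ has $\Div Z=(1-\theta)\psi^\sharp$.\qed

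Our minimizers will be obtained by freezing $t$. Fix $t_*\in\Theta$.

\begin{lemma}[slices]\label{slice}
Let $f$ be a vector-valued function of degree $\kappa$, and let $u:=f(\cdot,t_*)$, which is smooth on $Q\setminus K$.

(i) Let $\kappa=0$ and $s<n-2$, and let $f$ be injective on $\Lambda$. Then $u\in W^{1,2}(Q)\cap L^\infty$, and $u$ is discontinuous at every point of $K$.

(ii) Let $\kappa=1$, and let $G:=D_xf$ be injective on $\Lambda$. Then $u$ extends to a Lipschitz map on $Q$, we have $Du\in G(\Lambda)$ on $Q\setminus K$, and $Du$ is discontinuous at every point of $K$.
\end{lemma}

{\bf Proof.} The sets $S_w(D)$ cover $Q_0\setminus K$, and $u(S_wy)=\rho^{\kappa|w|}f(y,T_wt_*)$. On $Q\setminus Q_0$, both $u$ and $Du$ are bounded, because $S_i(Q\setminus Q_0)\subset D$.

In case (i), it follows that $\int_{Q\setminus K}|Du|^2\,dx\le C\sum_k(N\rho^{n-2})^k<\infty$. Almost every line parallel to an axis misses $K$, so $u\in W^{1,2}(Q)$. In case (ii), $u$ extends continuously by zero to $K$. It has bounded gradient off $K$, hence it is Lipschitz.

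Fix distinct points $y_1,y_2\in D$. By injectivity and compactness, the values of $f$, respectively $G$, at $(y_1,t)$ and $(y_2,t)$ differ by at least some $c>0$ for all $t\in\Theta$. Every neighbourhood of a point of $K$ contains some $S_w(D)$. So $u$, respectively $Du$, has essential oscillation at least $c$ there.\qed

\section{Quadratic energies}\label{sect:quad}

We begin with the simplest of the three constructions. Here and later, $j':=j+1$ modulo $n$.

\begin{proposition}[Cantor singularities for quadratic energies]\label{quad}
Statement (i) of Theorem \ref{main} holds.
\end{proposition}

{\bf Proof.} We first embed a neighbourhood of $\Lambda$ into $\R^{n+3}$. Choose $\eta\in C_c^\infty(Q)$ with $0\le\eta\le1$ and $\{\eta=1\}=Q_0$, and let $\tau:=\sum_i\eta\circ S_i^{-1}$. The circles
\[
\gamma_i(\tau):=i\,(1-\cos2\pi\tau,\ \sin2\pi\tau),\qquad i=1,\dots,N,
\]
in $\R^2$ meet only at $0$. Put $\Gamma(x):=\gamma_i(\tau(x))$ on $S_i(Q)$, and $\Gamma:=0$ elsewhere. The map
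\[
h(x,t):=\big((\eta-\tau)x,\ (\eta-\tau)t,\ \Gamma\big)
\]
vanishes for $x\in\bigcup_iS_i(Q_0)$ and for $x$ near $\partial Q$. Let $g:=h^\sharp$ in degree $0$.

Let $x\in Q_0\setminus\bigcup_{i,j}S_iS_j(\overline Q)$. The only representatives that can contribute to $g(x,t)$ are $(x,t)$ and, if $x\in S_i(Q)$, the point $(S_i^{-1}x,T_it)$. Hence, with $\tau=\tau(x)$,
\begin{equation}\label{emb}
g(x,t)=\big((1-\tau)x+\tau S_i^{-1}x,\ (1-\tau)t+\tau T_it,\ \gamma_i(\tau)\big),
\end{equation}
where $i$ is irrelevant if $\tau=0$. On $D$ we have $0\le\tau<1$. So the last component determines $\tau$, and also $i$ if $\tau\ne0$. The other two then determine $x$ and $t$. Thus $g$ is injective on $\Lambda$.

The right-hand side of \eqref{emb} is an immersion as a function of the independent variables $(x,t,\tau)$, since $\gamma_i'\ne0$. Hence $g$ is an immersion in the interior of the region where \eqref{emb} holds. Every point of $\Lambda$ has a representative in that interior: take the one in $D\times\Theta$, and replace it by the equivalent $(S_jx,T_j^{-1}t)$ if $x\in\partial Q_0$. By compactness, $g$ embeds a neighbourhood of $\Lambda$. Using a coordinate patch of $\NN$, we regard $g$ as an embedding into $\NN\subset\R^k$.

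Let $Z$ be the field of degree $-1$ given by Lemma \ref{div} for $\kappa=2$. The $1$-forms $Z_j\,dx_{j'}$ are invariant under \eqref{rel}, so they are forms on a neighbourhood of $\Lambda$. There are thus compactly supported smooth $1$-forms $\alpha_j$ on $\R^k$ with $g^*\alpha_j=Z_j\,dx_{j'}$ near $\Lambda$. For $z\in\R^{k\times n}$ with columns $z_1,\dots,z_n$, put
\[
L(y,z):=\sum_j d\alpha_j(y)(z_j,z_{j'}).
\]
Then $L(g,D_xg)=\Div Z>0$ on $\Lambda$. By Stokes' theorem, $\int_QL(v,Dv)\,dx$ depends only on the boundary values of $v\in W^{1,2}(Q,\R^k)$. Indeed, this holds for smooth maps, and the integral is continuous under strong $W^{1,2}$-convergence.

The matrix $D_xg/|D_xg|$ has degree $0$. Extend it to a tubular neighbourhood of the image of $g$, and cut it off close to $g(\Lambda)$. This gives $E\in C_c^\infty(\R^k,\R^{k\times n})$ with $|E|\le1$, with $E\circ g=D_xg/|D_xg|$ on $\Lambda$, and with $L(y,E(y))>0$ whenever $|E(y)|=1$. Define
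\[
W(y,z):=L(y,z)+A\big(|z|^2-\langle E(y),z\rangle^2\big).
\]
For $|z|=1$, the bracket is nonnegative, and it vanishes only if $z=\pm E(y)$, in which case $L(y,z)>0$. By compactness, $W(y,\cdot)$ is positive definite for all $y$ if $A$ is large. It equals $A|z|^2$ for $y$ outside a compact set.

Let $u:=g(\cdot,t_*)$. Then $W\ge L$ everywhere, with equality along $(u,Du)$. So for every $v$ with the boundary values of $u$,
\[
\int_QW(v,Dv)\,dx\ge\int_QL(v,Dv)\,dx=\int_QL(u,Du)\,dx=\int_QW(u,Du)\,dx.
\]
Lemma \ref{slice} (i) completes the proof.\qed

{\bf Remark.} The proof shows that $u$ minimizes even among maps to $\R^k$. The singularities are not forced by the topology of $\NN$.

\section{From null Lagrangians to integrands}\label{sect:int}

A {\em null form} is a linear combination $L$ of the $2\times2$ minors on $\R^{m\times n}$. It satisfies
\begin{equation}\label{null}
\int_QDL(Du)\cdot D\psi\,dx=0\qquad\mbox{for }u\in W^{1,2}(Q,\R^m),\ \psi\in W_0^{1,2}(Q,\R^m).
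\end{equation}
A {\em list} is a finite family $f=(f^1,\dots,f^m)$ of functions of degree $1$. Its gradient $G:=D_xf$ is a smooth map from a neighbourhood of $\Lambda$ to $\R^{m\times n}$, and we put $\Sigma:=G(\Lambda)$. We say that $L$ {\em exposes} $p\in\Lambda$ if
\begin{align*}
L(G(p')-G(p))&>0\quad\mbox{for all }p'\in\Lambda\setminus\{p\},\\
L(dG_p\,\dot p)&>0\quad\mbox{for all }\dot p\in T_pM\setminus\{0\}.
\end{align*}
For a probability measure $\nu$ on $\Lambda$, we write
\[
\Cov_L(\nu):=\int L(G)\,d\nu-L\Big(\int G\,d\nu\Big)=\frac12\iint L(G(p)-G(p'))\,d\nu(p)\,d\nu(p').
\]
Neither notion changes if we append functions to the list and let $L$ ignore them.

\begin{proposition}[construction of the integrand]\label{crit}
(i) If there is a list for which one null form exposes all points of $\Lambda$, then the conclusion of Theorem \ref{main} (ii) holds.

(ii) Suppose there is a list such that every point of $\Lambda$ is exposed by some null form, and every probability measure $\nu$ on $\Lambda$ other than a Dirac mass has $\Cov_L(\nu)\ne0$ for some null form $L$. Then the conclusion of Theorem \ref{main} (iii) holds.
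\end{proposition}

The proof is an extension argument in the spirit of \cite{SY,MS}, and uses two lemmas.

\begin{lemma}[supporting functions]\label{supp}
Suppose that every $p\in\Lambda$ is exposed by a null form $L_p$. Then there are a smooth $q\ge0$ on $\R^{m\times n}$ vanishing on $\Sigma$, a compact neighbourhood $U$ of $\Sigma$, a constant $c>0$, and null forms $L_X$, $X\in U$, taken from a finite set, such that
\begin{equation}\label{star}
q(Y)-q(X)-Dq(X)\cdot(Y-X)+L_X(Y-X)\ge c|Y-X|^2
\end{equation}
for all $X,Y\in U$. If $L_p=L$ for all $p$, we can take $L_X=\eps L$ for one $\eps>0$.
\end{lemma}

{\bf Proof.} $G$ is injective on $\Lambda$ and an immersion at its points, so it embeds a neighbourhood of $\Lambda$. Let $q\ge0$ be a smooth function that agrees near $\Sigma$ with the squared distance to the image.

At $X_0=G(p)$, the form $D^2q(X_0)$ is nonnegative with kernel $dG_p(T_pM)$, on which $L_p$ is positive definite. Hence $D^2q(X_0)+2\eps L_p$ is positive definite for all small $\eps$. By Taylor's formula, \eqref{star} holds with $L_X=\eps L_p$ for $X,Y$ in some ball $B_r(X_0)$.

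For $X=X_0$ and $Y\in\Sigma\setminus B_r(X_0)$, the left-hand side of \eqref{star} is $\eps L_p(Y-X_0)>0$. By continuity and compactness, \eqref{star} holds, with a smaller $c$, for all $X$ near $X_0$ and all $Y$ near $\Sigma$. A finite covering of $\Sigma$ finishes the proof. If $L_p=L$, compactness allows us to use the same $\eps$ at all points.\qed

\begin{lemma}[smoothing]\label{smooth}
Let $F_1:\R^{m\times n}\to\R$ be smooth near $\Sigma$ and equal to a quadratic polynomial outside a ball. Let $F_1-c|\cdot|^2$ be convex, respectively polyconvex. Then there is a smooth $F$ with bounded Hessian such that $F=F_1$ near $\Sigma$ and $F-\frac c2|\cdot|^2$ is convex, respectively polyconvex. If $F_1\ge0$, then $F\ge0$.
\end{lemma}

{\bf Proof.} Let $F_\delta$ be a standard mollification of $F_1$. Both convexity notions are preserved by translations and averages, so $F_\delta-c|\cdot|^2$ has the property in question. Also, $F_\delta$ is a quadratic polynomial outside a ball. Take a cutoff $0\le\chi\le1$ that equals $1$ near $\Sigma$ and has compact support in the region where $F_1$ is smooth. Put
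\[
F:=\chi F_1+(1-\chi)F_\delta.
\]
Then $F-F_\delta\to0$ in $C^2$ as $\delta\to0$. Thus $F-F_\delta+\frac c2|\cdot|^2$ is convex for small $\delta$.\qed

{\bf Proof of Proposition \ref{crit}.} Let $u:=f(\cdot,t_*)$. By Lemma \ref{slice} (ii), $u$ has the required regularity and singular set, and $Du\in\Sigma$ almost everywhere. Choose $r$ with $U\subset B_{r/2}(0)$.

(i) For $F_0:=q+\eps L$, inequality \eqref{star} says that
\[
P_X(Y):=F_0(X)+DF_0(X)\cdot(Y-X)+c|Y-X|^2\le F_0(Y)\qquad\mbox{for }X,Y\in U.
\]
For large $A$, the function
\[
F_1(Y):=\max\Big\{\sup_{X\in U}P_X(Y),\ A(|Y|^2-r^2)\Big\}
\]
equals $F_0$ on $U$ and satisfies the convex hypothesis of Lemma \ref{smooth}. The resulting $F$ has $DF=\eps DL$ on $\Sigma$. By \eqref{null}, $u$ solves the Euler--Lagrange system of $F$. By uniform convexity, it is the unique minimizer.

(ii) This time we put
\[
P_X(Y):=q(X)+Dq(X)\cdot(Y-X)-L_X(Y-X)+c|Y-X|^2.
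\]
By \eqref{star}, $\sup_{X\in U}P_X=q$ on $U$. Each $P_X-c|\cdot|^2$ is an affine function of the minors.

Let $\mathbf m(Y)$ be the vector of all minors of $Y$ of orders $1$ and $2$. If $\mathbf m(Y_0)$ lies in the convex hull of $\mathbf m(\Sigma)$, there is a probability measure $\nu$ on $\Lambda$ with $\int G\,d\nu=Y_0$ and with $\Cov_L(\nu)=0$ for all $L$. By assumption $\nu$ is a Dirac mass, so $Y_0\in\Sigma$. Hence for every $Y_0\notin\Sigma$, some affine function of $\mathbf m$ is positive at $Y_0$ and negative on $\Sigma$. Adding $c|\cdot|^2$ to a large multiple of it preserves these signs.

Finitely many functions $P'_1,\dots,P'_l$ obtained in this way have a positive maximum on the compact set $\overline{B_r(0)}\setminus\operatorname{int}U$. For large $A$, the function
\[
F_1(Y):=\max\Big\{\sup_{X\in U}P_X(Y),\ P'_1(Y),\dots,P'_l(Y),\ A(|Y|^2-r^2)\Big\}
\]
is nonnegative, equals $q$ near $\Sigma$, and satisfies the polyconvex hypothesis of Lemma \ref{smooth}. The resulting $F$ is nonnegative, and $F(Du)=0$ almost everywhere. So $u$ is a minimizer.\qed

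\section{Polyconvex integrands}\label{sect:poly}

In the polyconvex case the null form may depend on the point to be exposed, and this lets us use all $s<n$. We abbreviate
\[
J_{ij}(f,g):=\partial_if\,\partial_jg-\partial_jf\,\partial_ig.
\]

\begin{lemma}[null forms that ignore a point]\label{ignore}
Let $V\subset M$ be an open neighbourhood of $p\in\Lambda$. There are a list vanishing near $p$ and a null form $L$ such that $L(G)\ge0$ on $\Lambda$ and $L(G)>0$ on $\Lambda\setminus V$.
\end{lemma}

{\bf Proof.} Let $Z$ be the field of degree $1$ given by Lemma \ref{div} for $\kappa=0$. Choose a chart $B\times I'\subset V$, centred at $p=(x_0,t_0)$, on which $\Div Z>0$. In this chart,
\[
Z^0(x,t):=(x-x_0)\int_0^1\tau^{n-1}(\Div Z)(x_0+\tau(x-x_0),t)\,d\tau
\]
points away from $x_0$ and has the same divergence as $Z$. By the Poincar\'e lemma, $Z-Z^0=\Div a$ for a smooth skew-symmetric matrix field $a(x,t)$.

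Let $\chi=\chi_1(|x-x_0|)\chi_2(t)$ be a cutoff with values in $[0,1]$ and compact support in the chart. We take it equal to $1$ near $p$, with $\chi_1$ nonincreasing and $\chi_2\ge0$. The field of degree $1$
\[
Z':=Z-\big(\chi Z^0+\Div(\chi a)\big)^\sharp
\]
vanishes near $p$ and equals $Z$ off the chart. In the chart,
\[
\Div Z'=(1-\chi)\Div Z-D_x\chi\cdot Z^0\ge0.
\]

It remains to write $\Div Z'$ as $L(G)$. Cover $\Lambda\cap\supp Z'$ by finitely many charts whose closures miss $p$. Let $\theta_\beta$ be a subordinate partition of unity, and let $\chi_\beta$ be a cutoff in the same chart that equals $1$ near $\supp\theta_\beta$. The functions $\theta_\beta Z'_j$ and $(\chi_\beta x_{j'})^\sharp$ of degree $1$ vanish near $p$, and on $\Lambda$,
\[
\sum_{\beta,j}J_{jj'}\big(\theta_\beta Z_j',\,(\chi_\beta x_{j'})^\sharp\big)=\sum_{\beta,j}\partial_j(\theta_\beta Z'_j)=\Div Z'.
\]
This proves the lemma.\qed

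\begin{lemma}[exposing a point]\label{expose}
For every $p\in\Lambda$ there are a list and a null form that exposes all points of $\Lambda$ in a neighbourhood of $p$.
\end{lemma}

{\bf Proof.} Take a chart around $p$, and a cutoff $\chi$ in it that equals $1$ on an open neighbourhood $V$ of $p$. Let $\zeta_j:=x_1+{\rm i}x_j$ for $j=2,\dots,n$. Consider the real and imaginary parts of $(\chi\zeta_j^2)^\sharp$ and of $(\chi t\zeta_2)^\sharp$, in degree $1$. Let $L_0$ be the sum of the corresponding minors, taken in the columns $(1,j)$ and $(1,2)$ respectively. For $p_1=(x,t)$ and $p_2=(\tilde x,\tilde t)$ in $V$,
\[
L_0(G(p_2)-G(p_1))=4\sum_j|\tilde\zeta_j-\zeta_j|^2+|\tilde t-t|^2\ge|\tilde x-x|^2+|\tilde t-t|^2.
\]

Append the list from Lemma \ref{ignore}, and call its null form $L_1$. For $p_1$ near $p$ and $p_2\in\Lambda$, we have $L_1(G(p_2)-G(p_1))=L_1(G(p_2))$. This is nonnegative, and bounded below by a positive constant for $p_2$ in the compact set $\Lambda\setminus V$. Hence $L_0+AL_1$ has the required property for large $A$.\qed

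\begin{lemma}[detecting measures]\label{meas}
For every probability measure $\nu_0$ on $\Lambda$, there are a list, a null form $L$ and a weak-$*$ neighbourhood of $\nu_0$ in which $\Cov_L$ vanishes only at Dirac masses.
\end{lemma}

{\bf Proof.} First let $\nu_0=\delta_p$. Take $L$ from Lemma \ref{expose}. It exposes the points of a relatively open set $V\subset\Lambda$ containing $p$. Let $V_1$ be a relatively open neighbourhood of $p$ with $\overline{V_1}\subset V$. The bounded symmetric function $L(G(p_1)-G(p_2))$ is positive off the diagonal if one of the two points is in $V$. It is at least some $c>0$ on $V_1\times(\Lambda\setminus V)$.

Put $b:=\nu(\Lambda\setminus V)$. If $b=0$, then $\Cov_L(\nu)>0$ unless $\nu$ is a Dirac mass. If $b>0$, then
\[
\Cov_L(\nu)\ge c\,\nu(V_1)\,b-Cb^2.
\]
This is positive when $\nu(V_1)$ is close enough to $1$, which defines a weak-$*$ neighbourhood of $\delta_p$.

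Now let $\nu_0$ not be a Dirac mass. By continuity, it suffices to find a list and a null form with $\Cov_L(\nu_0)\ne0$. Suppose there are none. Writing $\mu(f):=\int D_xf\,d\nu_0\in\R^n$, we then have
\[
\int J_{ij}(f,g)\,d\nu_0=\mu_i(f)\mu_j(g)-\mu_j(f)\mu_i(g)
\]
for all $f,g$ of degree $1$. In particular, $\mu(f)$ and $\mu(g)$ are parallel if $f$ and $g$ have disjoint supports.

We claim that there is $p\in\Lambda$ such that the vectors $\mu(f)$, for $f$ vanishing near $p$, all lie on one line through $0$. Call a point {\em active} if each of its neighbourhoods contains the support of some $f$ with $\mu(f)\ne0$. If there is no active point other than some $p$, a partition of unity gives $\mu(f)=0$ for all $f$ vanishing near $p$. If there are two active points, choose $f_1,f_2$ with disjoint compact supports and $\mu(f_1),\mu(f_2)\ne0$. These two vectors are parallel. Every $f$ is a sum of a function vanishing near $\supp f_1$ and one vanishing near $\supp f_2$, so $\mu(f)$ is parallel to them as well. The claim follows.

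Apply Lemma \ref{ignore} at $p$, with any neighbourhood $V$. The matrix $\int G\,d\nu_0$ has rank at most one, so
\[
\int L(G)\,d\nu_0=L\Big(\int G\,d\nu_0\Big)=0.
\]
Hence $\nu_0(\Lambda\setminus V)=0$. As $V$ was arbitrary, $\nu_0=\delta_p$, a contradiction.\qed

\begin{proposition}[Cantor singularities for polyconvex integrands]\label{poly}
Statement (iii) of Theorem \ref{main} holds.
\end{proposition}

{\bf Proof.} Both $\Lambda$ and its space of probability measures are compact. So finitely many of the neighbourhoods from Lemmas \ref{expose} and \ref{meas} cover them. The union of the corresponding lists satisfies the assumptions of Proposition \ref{crit} (ii).\qed

\section{Uniformly convex integrands}\label{sect:conv}

From now on $s<n-2$. In particular $n\ge3$, and $K^*$ lies in the hyperplane $\{x_n=0\}$. We need a single null form that is positive on all differences $G(p)-G(p')$.

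For compactly supported maps this is impossible, because a null Lagrangian has integral zero. Our plan is to move the unavoidable negative part out to a large distance $\ell$, where it is spread over a volume $\ell^n$. After periodization, about $\ell^s$ such pieces overlap, and two derivatives cost a factor $\ell^2$. The total error is then of order $\ell^{s+2-n}$.

We first fix the geometry. Let $y\in\overline D$. The ray from $y$ in the direction $e_n$, or $-e_n$ if $y_n<0$, misses the closed set $K\cup(\{x_n=0\}\setminus Q)$, which contains $K^*$. Its distance from that set grows linearly. Hence there are $c_0>0$, finitely many balls $B_\beta$ covering $\overline D$, and spherical caps $\Omega_\beta\subset S^{n-1}$, with the following properties. The closure of the doubled ball $2B_\beta$ lies in $Q\setminus K$, the set $2B_\beta\times I$ is a chart, and the cone
\[
\mathcal C_\beta:=\{y+\tau\omega:\ y\in\overline{2B_\beta},\ \tau\ge0,\ \omega\in\Omega_\beta\}
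\]
is $2c_0$-admissible.

Let $J=J(c_0)$ be as in Lemma \ref{per}, and put $I_w:=T_w(I)$ for $|w|=J$. These intervals have disjoint closures, and the charts $B_\beta\times I_w$ cover $\Lambda$. Unless indicated otherwise, constants in this section depend only on these choices, and not on the parameters $\ell$ and $\lambda$ below.

Let $H(x,y)$ be a smooth kernel supported in $A\times A$, with $A$ compact and $c_0$-admissible. We periodize $(1+tt')H(x,x')$ in degree $0$ in both points. That is, for $p=\pi(x,t)$ and $p'=\pi(x',t')$ with $x,x'\in Q_J$, we put
\begin{equation}\label{Hsharp}
H^\sharp(p,p'):=\sum_{v,v'}\big(1+(T_vt)(T_{v'}t')\big)\,H(S_v^{-1}x,S_{v'}^{-1}x').
\end{equation}
We also write
\[
\Box H(p,p'):=H^\sharp(p,p)+H^\sharp(p',p')-H^\sharp(p,p')-H^\sharp(p',p).
\]
Suppose that
\begin{equation}\label{kernel}
H=\sum_{i,j}(\partial_{x_i}\partial_{y_j}-\partial_{x_j}\partial_{y_i})a_{ij}(x,y),
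\end{equation}
where each $a_{ij}$ is a finite sum of products $f(x)g(y)$ of smooth functions supported in $A$. Form the list of all $f^\sharp$, $g^\sharp$, $(tf)^\sharp$ and $(tg)^\sharp$, in degree $1$. Expanding \eqref{Hsharp} shows that
\begin{equation}\label{BoxL}
\Box H(p,p')=L(G(p)-G(p')),
\end{equation}
where $L$ is the sum of the minors $J_{ij}(f^\sharp,g^\sharp)$ and $J_{ij}((tf)^\sharp,(tg)^\sharp)$.

We now choose $H$. Fix $\phi_\beta\in C_c^\infty(2B_\beta)$ with $0\le\phi_\beta\le1$ and $\phi_\beta=1$ on $B_\beta$. Fix a smooth $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let $\mu_\beta$ be the probability measure on pairs $(\omega,\xi)$ for which $\omega$ is uniformly distributed in $\Omega_\beta$, and $\xi$ is then uniformly distributed in $\{\xi\perp\omega,\ 1\le|\xi|\le2\}$. For large $\ell$ and $\lambda\ge1$, put
\begin{gather*}
b(x,y):=\int_0^\infty\chi(\tau/\ell)\,\phi_\beta(x-\tau\omega)\,\phi_\beta(y-\t\omega)\,d\tau\Big|_{\t=\tau},\\
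\vartheta:=\lambda\,\xi\cdot(x-y),\qquad
\mathcal D:=\partial^x_\omega\partial^y_\xi-\partial^x_\xi\partial^y_\omega,
\end{gather*}
where both factors in $b$ are shifted by the same vector $\tau\omega$, and $\partial^x_\omega:=\omega\cdot D_x$ and so on. Define
\[
H:=-\sum_\beta\int\mathcal D\Big(\frac{b\,\sin\vartheta}{\lambda|\xi|^2}\Big)\,d\mu_\beta(\omega,\xi).
\]
This has the form \eqref{kernel} with smooth $a_{ij}$, compactly supported in $\bigcup_\beta\mathcal C_\beta\times\mathcal C_\beta$. The $a_{ij}$ are not yet finite sums of products.

Since $\xi\perp\omega$, the phase $\vartheta$ is constant in the direction $\omega$, and
\[
-\mathcal D\Big(\frac{b\,\sin\vartheta}{\lambda|\xi|^2}\Big)=(\partial^x_\omega b+\partial^y_\omega b)\cos\vartheta-\frac{(\mathcal Db)\sin\vartheta}{\lambda|\xi|^2}.
\]
We integrate by parts in $\tau$ in the first term and obtain $H=H_0+H_1+H_2$, where
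\begin{align*}
H_0&:=\sum_\beta\phi_\beta(x)\phi_\beta(y)\int\cos\vartheta\,d\mu_\beta,\\
H_1&:=\sum_\beta\frac1\ell\int\!\!\int_\ell^{2\ell}\chi'(\tau/\ell)\,\phi_\beta(x-\tau\omega)\,\phi_\beta(y-\tau\omega)\cos\vartheta\,d\tau\,d\mu_\beta,\\
H_2&:=-\frac1\lambda\sum_\beta\int\frac{(\mathcal Db)\sin\vartheta}{|\xi|^2}\,d\mu_\beta.
\end{align*}

Let $p=(y,t)$ be a point of a chart $B_\beta\times I_w$, and let $p'$ be a point of $\Lambda$ or of the same chart. We put
\[
\delta(p,p'):=\min\{1,\ \lambda|y-y'|+|t-t'|\}\quad\mbox{if }p'=(y',t')\in2B_\beta\times I,
\]
and $\delta(p,p'):=1$ otherwise.

\begin{lemma}[the main term]\label{mainterm}
For such $p$ and $p'$, we have $\Box H_0(p,p')\ge c\,\delta(p,p')^2$.
\end{lemma}

{\bf Proof.} Let $\Phi_{\beta,\xi}$ be the periodization in degree $0$ of the $\mathbb C^2$-valued function $\phi_\beta(x)e^{{\rm i}\lambda\xi\cdot x}(1,t)$. It is given by this formula in the chart $2B_\beta\times I$, and vanishes off it. By \eqref{Hsharp},
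\[
\Box H_0(p,p')=\sum_\beta\int|\Phi_{\beta,\xi}(p)-\Phi_{\beta,\xi}(p')|^2\,d\mu_\beta.
\]
We keep only the term whose $\beta$ belongs to $p$, so that $\phi_\beta(y)=1$. If $p'$ is off the chart $2B_\beta\times I$, this term is at least $1$.

Otherwise, the integrand is $|1-z|^2+|t-t'z|^2$, where $z:=\phi_\beta(y')e^{{\rm i}\xi\cdot h}$ and $h:=\lambda(y'-y)$. Distinguishing whether $\phi_\beta(y')\ge\frac12$ or not, we find
\[
|1-z|^2\ge\tfrac18(1-\cos\xi\cdot h).
\]
We also have $|t-t'|\le|t-t'z|+|1-z|$.

For fixed $\omega$, the mean of $1-\cos\xi\cdot h$ over $\xi$ is at least $c\min\{1,|h^\perp|^2\}$, where $h^\perp$ is the projection of $h$ to $\omega^\perp$. And $|h^\perp|\ge c|h|$ for at least half of the $\omega\in\Omega_\beta$. Altogether, the term is at least $c\min\{1,|h|^2\}+c|t-t'|^2$.\qed

For a kernel $E$, let $\|E\|$ be the supremum of $|\partial\partial'E^\sharp|$ over all products of two of the charts $2B_\beta\times I_w$. Here $\partial$ runs through the identity, $\lambda^{-1}\partial_{y_j}$ and $\partial_t$, acting on the first point, and $\partial'$ runs through the same operators acting on the second.

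\begin{lemma}[the errors]\label{errors}
For $p$ and $p'$ as above, $|\Box E(p,p')|\le C\|E\|\,\delta(p,p')^2$. Moreover,
\[
\|H_1\|\le C\ell^{s+2-n},\qquad\|H_2\|\le C(\ell)\,\lambda^{-1}.
\]
\end{lemma}

{\bf Proof.} We always have $|\Box E|\le4\|E\|$. If $p'$ lies in the convex chart $2B_\beta\times I_w$ belonging to $p$, then $\Box E(p,p')$ is the double integral of the mixed second derivative of $E^\sharp$ along the segment from $p$ to $p'$. It is thus bounded by $C\|E\|(\lambda|y-y'|+|t-t'|)^2$. If $p'$ does not lie in that chart, then $\delta(p,p')\ge c$, because the intervals $I_w$ are a positive distance apart. This proves the first claim.

On the support of $H_1$, we have $|x-y|\le C$, and both $|x|$ and $|y|$ are comparable to $\ell$. For fixed $x$, the set of $(\tau,\omega)\in[\ell,2\ell]\times S^{n-1}$ with $x-\tau\omega\in2B_\beta$ has measure at most $C\ell^{1-n}$, by polar coordinates. Therefore
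\begin{equation}\label{tail}
|D_x^iD_y^jH_1|\le C\lambda^{i+j}\ell^{-n}\qquad\mbox{for }i,j\in\{0,1\}.
\end{equation}

To evaluate \eqref{Hsharp} at a point $(y,t)$ of $2B_\beta\times I_w$, we use the representative $(S_wy,T_w^{-1}t)$. Its first coordinate has distance between $c$ and $C$ from $K$. By the lower bound in \eqref{dist}, and by the upper bound, whose constant does not depend on $A$, the words $v,v'$ in a nonzero term of $H_1^\sharp$ satisfy
\[
c\le\rho^{|v|}\ell\le C,\qquad c\le\rho^{|v'|}\ell\le C.
\]
So only boundedly many lengths occur, and there are at most $C\ell^s$ words $v$, since $N=\rho^{-s}$.

For words $v'$ of a given length, the points $S_{v'}^{-1}x'$ are at least $2$ apart, because the cubes $S_{v'}(Q)$ are disjoint. As $H_1$ vanishes for $|x-y|>C$, only boundedly many $v'$ go with each $v$. Thus $H_1^\sharp$ has at most $C\ell^s$ nonzero terms. In each of them, a derivative in the chart coordinate $y$ or $y'$ produces a factor at most $C\ell$ from the chain rule. A derivative in $t$ or $t'$ produces a bounded factor. Now \eqref{tail} gives $\|H_1\|\le C\ell^s\,\ell^2\,\ell^{-n}$.

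Finally, $|D_x^iD_y^jH_2|\le C(\ell)\lambda^{i+j-1}$. The number of terms in $H_2^\sharp$ and the chain rule factors are bounded in terms of $\ell$ alone. This gives the last claim.\qed

\begin{proposition}[Cantor singularities for convex integrands]\label{conv}
Statement (ii) of Theorem \ref{main} holds.
\end{proposition}

{\bf Proof.} Let $\eps>0$. Since $s<n-2$, we can choose first $\ell$ and then $\lambda$ so large that $\|H_1\|+\|H_2\|<\eps$.

Choose a compact $c_0$-admissible set $A$ such that the $a_{ij}$ are supported in the interior of $A\times A$. Using Fourier series in a large cube and cutoffs in $x$ and in $y$, approximate the $a_{ij}$ in $C^4$ by finite sums of products $f(x)g(y)$ supported in $A\times A$. Let $\widetilde H$ be the corresponding kernel \eqref{kernel}. For fixed $A$, the sum \eqref{Hsharp} has boundedly many terms in our charts. So a good enough approximation satisfies $\|\widetilde H-H\|<\eps$.

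If $\eps$ is small, \eqref{BoxL} and Lemmas \ref{mainterm} and \ref{errors} give a list and a null form with
\[
L(G(p)-G(p'))=\Box\widetilde H(p,p')\ge c\,\delta(p,p')^2.
\]
This holds for $p$ in any chart $B_\beta\times I_w$, and for $p'$ in $\Lambda$ or in the same chart. Taking $p,p'\in\Lambda$ gives the first condition for $L$ to expose $p$. Letting $p'\to p$ in the chart gives the second. Proposition \ref{crit} (i) completes the proof.\qed

\begin{thebibliography}{MMT}
\small
\bibitem[Ba]{Ba} J.~M.~Ball, Convexity conditions and existence theorems in nonlinear elasticity. Arch. Rational Mech. Anal. 63 (1977), 337--403.
\bibitem[Ev]{Ev} L.~C.~Evans, Quasiconvexity and partial regularity in the calculus of variations. Arch. Rational Mech. Anal. 95 (1986), 227--252.
\bibitem[Ga]{Ga} A.~Gastel, Regularity issues for Cosserat continua and $p$-harmonic maps. arXiv:1704.08856.
\bibitem[GN]{GN} A.~Gastel, P.~Neff, Regularity for a geometrically nonlinear flat Cosserat micropolar membrane shell with curvature. arXiv:2211.10645.
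\bibitem[Gi]{Gi} M.~Giaquinta, Multiple integrals in the calculus of variations and nonlinear elliptic systems. Princeton University Press, 1983.
\bibitem[GG1]{GG1} M.~Giaquinta, E.~Giusti, On the regularity of the minima of variational integrals. Acta Math. 148 (1982), 31--46.
\bibitem[GG2]{GG2} M.~Giaquinta, E.~Giusti, The singular set of the minima of certain quadratic functionals. Ann. Scuola Norm. Sup. Pisa 11 (1984), 45--55.
\bibitem[GM]{GM} E.~Giusti, M.~Miranda, Un esempio di soluzioni discontinue per un problema di minimo relativo ad un integrale regolare del calcolo delle variazioni. Boll. Un. Mat. Ital. (4) 1 (1968), 219--226.
\bibitem[HKL]{HKL} R.~Hardt, D.~Kinderlehrer, F.-H.~Lin, Existence and partial regularity of static liquid crystal configurations. Comm. Math. Phys. 105 (1986), 547--570.
\bibitem[JLY]{JLY} W.~Jiang, C.~Li, W.~Yu, Prescribed singular sets for stationary harmonic maps. arXiv:2609.21443.
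\bibitem[KM]{KM} J.~Kristensen, G.~Mingione, The singular set of Lipschitzian minima of multiple integrals. Arch. Ration. Mech. Anal. 184 (2007), 341--369.
\bibitem[KT]{KT} J.~Kristensen, A.~Taheri, Partial regularity of strong local minimizers in the multi-dimensional calculus of variations. Arch. Ration. Mech. Anal. 170 (2003), 63--89.
\bibitem[Li]{Li} F.-H.~Lin, Une remarque sur l'application $x/|x|$. C. R. Acad. Sci. Paris 305 (1987), 529--531.
\bibitem[Liu]{Liu} Z.~Liu, On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities. Preprint, 2021.
\bibitem[Lu]{Lu} S.~Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. Indiana Univ. Math. J. 37 (1988), 349--367.
\bibitem[Ma]{Ma} J.~Mal\'y, Nonisolated singularities of solutions to a quasilinear elliptic system. Comment. Math. Univ. Carolin. 29 (1988).
\bibitem[MMT]{MMT} K.~Mazowiecka, M.~Mi\'skiewicz, P.~Tokarczuk, Regularity of minimizing $p$-harmonic maps from $B^3$ to $\mathbb S^3$. arXiv:2609.27516.
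\bibitem[Mi]{Mi} G.~Mingione, Regularity of minima: an invitation to the dark side of the calculus of variations. Appl. Math. 51 (2006), 355--426.
\bibitem[MS]{MS} C.~Mooney, O.~Savin, Some singular minimizers in low dimensions in the calculus of variations. Arch. Ration. Mech. Anal. 221 (2016), 1--22.
\bibitem[MuS]{MuS} S.~M\"uller, V.~\v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity. Ann. of Math. 157 (2003), 715--742.
\bibitem[Ne]{Ne} J.~Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity. In: Theory of nonlinear operators, Akademie-Verlag, Berlin, 1977, 197--206.
\bibitem[Ph]{Ph} D.~Phillips, On one-homogeneous solutions to elliptic systems in two dimensions. C. R. Math. Acad. Sci. Paris 335 (2002), 39--42.
\bibitem[SU]{SU} R.~Schoen, K.~Uhlenbeck, A regularity theory for harmonic maps. J. Differential Geom. 17 (1982), 307--335.
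\bibitem[Sm]{Sm} S.~Smale, Differentiable dynamical systems. Bull. Amer. Math. Soc. 73 (1967), 747--817.
\bibitem[SY]{SY} V.~\v Sver\'ak, X.~Yan, A singular minimizer of a smooth strongly convex functional in three dimensions. Calc. Var. Partial Differential Equations 10 (2000), 213--221.
\bibitem[Sz]{Sz} L.~Sz\'ekelyhidi, Jr., The regularity of critical points of polyconvex functionals. Arch. Ration. Mech. Anal. 172 (2004), 133--152.
\end{thebibliography}

\end{document}
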